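\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\bb}{\mathbf b}

\begin{document}

\centerline{\bf Balanced presentations of the trivial group}
\centerline{\bf with no computable bound on their complexity.}
\vskip 1truecm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We prove that no algorithm decides whether a presentation with two generators and two relators defines the trivial group, even when one of the relators is fixed. As a consequence, for such presentations of the trivial group the area of a generator, and the number of Tietze transformations needed to reach the empty presentation, can exceed every computable function of the length.

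\section{Introduction}

In this paper we construct presentations
\[
\langle\, c,m \mid c^Nmc^N=mc^Nm,\ a=1\,\rangle
\]
of the trivial group, where $N$ is an absolute constant and only the word $a$ varies, whose triviality is as hard to verify as the halting of a Turing machine. The area of each generator, and the number of elementary Tietze transformations leading to the empty presentation, eventually exceed any given computable function of the length of $a$.

Lishak \cite{Lis} obtained, with two generators and two relators, a lower bound that is a tower of exponentials whose height is logarithmic in the length. Bridson \cite{Bri} independently obtained a bound of the same kind with four or more generators. Both constructions start from the Baumslag--Gersten group. See \cite{LN} for geometric applications and \cite{Lac} for a recent account. We know of no earlier lower bound for balanced presentations that goes beyond towers of exponentials.

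Our bound comes from a negative solution of the Magnus problem \cite[Problem 1.12]{Kou}, which asks for an algorithm recognizing the trivial group among balanced presentations. The closest earlier results are those of Kegel, Li and Ren \cite{KLR}. Improving on work of Borisov, Gordon and Tancer, they proved that triviality is undecidable for presentations with $4$ generators and $11$ relators, and for presentations with $2$ generators and $10$ relators. They also found a $9$-relator group with unsolvable word problem, and showed that $\#_7(S^2\times S^2)$ is topologically unrecognizable and $\#_9(S^2\times S^2)$ is smoothly unrecognizable. Burke \cite{Bur} proved that PL recognition of $\#_2(S^2\times S^2)$ is PSPACE-hard. Our construction gives a $2$-relator group with unsolvable word problem, and it shows that $S^4$ is topologically unrecognizable and that $S^2\times S^2$ is PL unrecognizable.

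In one respect our examples give less than those of \cite{Lis} and \cite{Bri}: we do not know whether they satisfy the Andrews--Curtis conjecture, stable or not. We therefore allow empty relators to be added, which makes the number of transformations finite, and we prove the lower bound for this larger set of moves. It follows that either the stable Andrews--Curtis conjecture is false, or the number of moves that it requires has no computable bound. For the same reason we do not settle the recognition problem for the standard PL $4$-sphere.

Our approach is to make one relator do the work of many. If a relation equates a word with something that commutes with $s$, then that word commutes with $s$. This observation also lies behind the triviality of the Akbulut--Kirby presentations \cite{AK}. We apply it three times in succession, each time to the relations obtained at the previous stage. Two of the devices we use are familiar from short presentations of finite groups: separating the factors of a relator by elements of coprime orders, and using an affine group to deduce many relations from one (see \cite{GKKL}, and \cite{Cor} for wreath products). The use of commutators supported on a single coordinate of a wreath product goes back to \cite{NN}, and the collapse of a group caused by one trivial word follows the pattern of the Adian--Rabin theorem. The step that lets us keep the presentation balanced is an identity in the braid group on three strands, Lemma \ref{braid}.

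\section{Main Results}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$, and $l(w)$ is the length of a word $w$. For a presentation $\mu$, $\Area_\mu(w)$ is the least number of $2$-cells in a van Kampen diagram for $w$; it is infinite if $w\ne1$ in the group.

\begin{defn}
The \emph{elementary Tietze transformations} of a presentation are:
\begin{enumerate}
\item inserting or deleting a subword $x^{\pm1}x^{\mp1}$ in a relator, where $x$ is a generator;
\item permuting a relator cyclically;
\item inverting a relator;
\item multiplying a relator by another one;
\item adding a new generator $x$ together with the relator $x$, or the reverse;
\item adding or deleting an empty relator.
\end{enumerate}
Let $T(\mu)$ be the least number of them that takes $\mu$ to the empty presentation.
\end{defn}

By Tietze's theorem, $T(\mu)$ is finite exactly when $\mu$ presents the trivial group. The transformations counted in \cite{Lis} are (1)--(5), so a lower bound for $T$ applies to that count as well.

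Let $N$ be the integer defined in \eqref{const} below. For a word $a$ in $c,m$ put
\[
\mu(a)=\langle\, c,m\mid c^Nmc^Nm^{-1}c^{-N}m^{-1},\ a\,\rangle .
\]

\begin{thm}\label{main}
Let $F:\mathbb N\to\mathbb N$ be computable. For every sufficiently large $n$ there is a word $a$ with $l(a)\le n$ such that $\mu(a)$ presents the trivial group and each of
\[
T(\mu(a)),\qquad \Area_{\mu(a)}(c),\qquad \Area_{\mu(a)}(m)
\]
is greater than $F(n)$.
\end{thm}

We will deduce this from the following reduction.

\begin{thm}\label{second}
There is an algorithm which, given a finite presentation of a group $G$ and a word $w$ in its generators, produces a word $a_w$ in $c,m$ with the following properties.
\begin{enumerate}
\item If $w=1$ in $G$, then $\mu(a_w)$ presents the trivial group.
\item If $w\ne1$ in $G$, then $c$ and $m$ are nontrivial in the group presented by $\mu(a_w)$.
\end{enumerate}
Moreover $l(a_w)\le C(l(w)+1)$, where $C$ depends only on the presentation of $G$.
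\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}
\item No algorithm decides whether a presentation with two generators and two relators defines the trivial group. No algorithm decides whether a finite $2$-complex is contractible.
\item Some group with two generators and two relators contains a copy of every finitely presented group. In particular, its word problem is unsolvable.
\item No algorithm decides whether a closed PL $4$-manifold is homeomorphic to $S^4$. No algorithm decides whether it is PL homeomorphic to $S^2\times S^2$.
\end{enumerate}
\end{cor}

The number of relators is optimal, since one-relator groups have solvable word problem by a theorem of Magnus.

Here is an outline of the proof of Theorem \ref{second}. The relation $a_w=1$ will have the form $\rho=yZ$, where $y$ is a longitude of the trefoil group $\langle c^N,m\rangle$ and $Z$ is a word in $c$ and $y$. The right side commutes with $c^N$, so $\rho$ does too. This alone forces $\rho=y$ and $y^d=y^3$, where $d$ is a power of $c$. Thus we gain a Baumslag--Solitar relation, and the relation $Z=1$ is still available. Next, $y$ has finite order, and conjugation by powers of $d$ extracts three commutation relations from $Z=1$. Two of them complete the presentation of a group $H$ which encodes the word problem of $G$. The third makes everything collapse if $w=1$. If $w\ne1$, we build a nontrivial quotient from a finite Heisenberg group and $H$, using amalgams, HNN extensions and small cancellation.

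We now define $a_w$. For $i=0,1,2,\dots$ let
\begin{equation}\label{V}
V_i(g,c)=\prod_{e=40i,\,40i+8,\dots,\,40i+32}
g\,c^{\,e+2}\,g^{-1}c^{-e-4}\,g\,c^{-e-6}\,g^{-1}c^{\,e+8}.
\end{equation}
The absolute values of the twenty exponents of $c$ are $40i+2,40i+4,\dots,40i+40$. Both variables have exponent sum zero, so $V_i(g,c)=1$ whenever $g$ and $c$ commute.

\begin{defn}\label{six}
Let $G=\langle g_1,\dots,g_h\mid r_1,\dots,r_n\rangle$. Let $\ell>n$ be a prime with $\ell\equiv3\pmod4$, let $k$ be an integer generating the subgroup of squares in $(\Z/\ell^2)^*$, and let $p>80(h+1)$ be an integer. In the free group on $x,\tau$ put
\[
\hat g_i=V_i(x,x^{\tau^\ell})\qquad(0\le i\le h).
\]
For a word $w$ in $g_1,\dots,g_h$, let $\hat w$ be the same word in $\hat g_1,\dots,\hat g_h$. Set
\[
\sigma=\hat r_1^{\,\tau}\,\hat r_2^{\,\tau^2}\cdots\hat r_n^{\,\tau^n},\qquad v_w=[\hat w,\hat g_0],
\]
\[
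H(G;\ell,k,p)=\langle\, x,\tau,u\mid x^p,\ \tau^{\ell^2},\ [x,u],\ \tau^u\tau^{-k},\ [x,x^\tau],\ [\tau,\sigma]\,\rangle .
\]
\end{defn}

Fix the constants
\begin{equation}\label{const}
\begin{gathered}
q_1=1871,\qquad q_2=23^2,\qquad q_3=34511,\qquad q=q_1q_2q_3,\\
D=3^{4301}-1,\qquad L=5\cdot4301\,q,\qquad \Theta=3^{2L}-1,\qquad N=2000L .
\end{gathered}
\end{equation}

\begin{rem}\label{arith}
We need only the following properties of these numbers. The $q_i$ are odd and pairwise coprime, and $L\equiv1\pmod 6$. Since $3^{17}-1=2q_1q_3$, the order of $3$ is $17$ modulo $q_1$ and modulo $q_3$. Since $3^{11}-1=2\cdot23\cdot3851$ and $23\nmid3851$, the order of $3$ modulo $q_2$ is $253=11\cdot23$. Hence $3^{17}$ generates the squares in $(\Z/q_2)^*$. As $4301=17\cdot253$, we have $q\mid D$. Therefore $(1+D)^q\equiv1\pmod{qD}$, and $qD$ divides $3^L-1$ and $\Theta$.
\end{rem}

Given $G$ and $w$, apply Definition \ref{six} with any admissible parameters. This gives a group $G_1$ with three generators and six relators, and a word $w_1=v_w$. Apply the definition again, to $G_1$ and $w_1$, and put
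\[
H=H(G_1;\,23,\,3^{17},\,q_1),\qquad v=v_{w_1}.
\]
From now on $\sigma=\sigma(x,\tau)$ and $v=v(x,\tau)$ are the words from this second application. Define words in $c$ and $m$ by
\begin{equation}\label{words1}
\begin{gathered}
d=c^{1000},\qquad u=d^{17},\qquad \delta=d^{4301},\qquad s=d^{2L}=c^N,\\
y=(sm)^3s^{-6},\qquad t_i=y^{\Theta/(q_iD)},\qquad x_i=t_i^{D}=y^{\Theta/q_i}\quad(i=1,2,3),
\end{gathered}
\end{equation}
and
\begin{equation}\label{words2}
\begin{gathered}
b=V_1(x_3,c),\qquad b'=V_2(x_1x_2,c),\qquad \tau=x_2^{\,b},\\
f_1=x_1^{\,\tau},\qquad f_2=b\,\sigma(x_1,\tau)\,b^{-1},\qquad f_3=d\cdot v(x_1,\tau)^{b'},\\
Z=[t_1,f_1]\,[t_2,f_2]\,[t_3,f_3]\;V_3(f_3,c)\;c^{-1}.
\end{gathered}
\end{equation}
Finally let $a_w=y^{-1}m^{-2}s\,m^d\,Z^{-1}$. Thus $\mu(a_w)$ presents the group
\begin{equation}\label{B}
B=\langle\, c,m\mid sms=msm,\ \ m^{-2}s\,m^d=yZ\,\rangle .
\end{equation}
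The construction is effective, and for fixed $G$ the length of $a_w$ is at most linear in $l(w)$.

\section{Proofs}

We use small cancellation theory over an amalgam $P=M*_AC$ in the following form \cite[Chapter V, Theorem 11.2]{LS}. Length means the number of syllables in a normal form. An element with normal form $z_1\cdots z_n$ is weakly cyclically reduced if $n\le1$ or $z_nz_1\notin A$. A set $\mathcal R$ of such elements is symmetrized if it contains every weakly cyclically reduced conjugate of $r^{\pm1}$ for each $r\in\mathcal R$. A piece is a common initial factor of two distinct elements of $\mathcal R$; its last syllable may merge with the next one, but may not cancel into $A$. If each $r\in\mathcal R$ has length greater than $6$, and each of its pieces has less than one sixth of its length, then $M$ and $C$ embed in $P/\langle\!\langle\mathcal R\rangle\!\rangle$.

\begin{lem}\label{sc}
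Let $M$ be a group, let $d\in M$ be trivial or of infinite order, and put $A=\langle d\rangle$. Let $I\subset\{0,\dots,h\}$ and $j>80(h+1)$. For $i\in I$ let $\eta_i,\beta_i\in M$ and $\epsilon_i\in\{0,1\}$. Assume that
\begin{enumerate}
\item[(i)] $\eta_i\notin A$ and $\beta_i^{-1}\eta_i\notin A$;
\item[(ii)] if $\alpha\in A$ and $\alpha^{\eta_i}\in A$, then $\alpha$ commutes with $\eta_i$ and with $\beta_i$.
\end{enumerate}
Then $M$ embeds in a group containing an element $c$ such that $c^j=d$ and $V_i(\eta_i,c)=\beta_ic^{\epsilon_i}$ for all $i\in I$.
\end{lem}

\begin{proof}
Let $C=\langle c\rangle$ be the cyclic group containing $A$ with index $j$, where $c^j=d$. In $M*_AC$ consider $r_i=\beta_i^{-1}V_i(\eta_i,c)c^{-\epsilon_i}$. By (i), $r_i$ is cyclically reduced of length $40$. One of its syllables in $M$ is $\beta_i^{-1}\eta_i$, and the others are $\eta_i^{\pm1}$. The exponents of $c$ in all the words $r_i^{\pm1}$ are pairwise distinct modulo $j$.

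Let $\mathcal R$ be the symmetrized set generated by the $r_i$. By the conjugacy theorem for amalgams, each element of $\mathcal R$ can be written as
\[
r=\gamma\,(z_2\cdots z_{40}z_1)\,\gamma^{-1},
\]
where $z_1\cdots z_{40}$ is a cyclic permutation of the syllables of some $r_i^{\pm1}$, and $\gamma\notin A$ lies in the same factor as $z_1$. This element has length $40$ or $41$, and it has a normal form beginning with $\gamma,z_2,\dots,z_5$.

Suppose that $r$ and $r'=\gamma'(z_2'\cdots z_{40}'z_1')\gamma'^{-1}$ have a common initial factor of length at least $6$. By the normal form theorem there are $\alpha_1,\dots,\alpha_5\in A$ with
\[
\gamma'=\gamma\alpha_1,\qquad z_n'=\alpha_{n-1}^{-1}z_n\alpha_n\quad(2\le n\le5).
\]
One of $z_2,z_3$ is a power of $c$. Its exponent agrees modulo $j$ with that of the corresponding syllable of $r'$, and this exponent determines the relator, its sign and the cyclic permutation. Hence $z_n'=z_n$ for all $n$, and $\alpha_{n-1}^{z_n}=\alpha_n$ for $2\le n\le 5$.

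Two of $z_2,\dots,z_5$ lie in $M$, so at least one of them, say $z_n$, equals $\eta_i^{\pm1}$. By (ii), $\alpha_{n-1}=\alpha_n$, and this element commutes with every syllable of $r_i$. It follows that $\alpha_1=\alpha_n$, and so $r'=r$. Thus pieces have length at most $5<40/6$, and the theorem quoted above applies.
\end{proof}

Next we show that the six relators of Definition \ref{six} encode the word problem of $G$.

\begin{lem}\label{wreath}
The following hold in $H(G;\ell,k,p)$.
\begin{enumerate}
\item If $w=1$ in $G$, then $v_w=1$. Otherwise $v_w$ has infinite order.
\item The subgroup $\langle\hat g_1,\dots,\hat g_h\rangle$ is a central extension of $G$.
\item The elements $x$ and $\tau$ have orders $p$ and $\ell^2$. There is a homomorphism onto $\Z$ sending $u$ to $1$ and $x,\tau$ to $0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\in\Z/\ell^2$ put $x(i)=x^{\tau^i}$. Then $x(i)^\tau=x(i+1)$ and $x(i)^u=x(ki)$. Since $-1$ is not a square, every unit of $\Z/\ell^2$ has the form $\pm k^e$. Conjugating the relation $[x(0),x(1)]=1$, we see that $x(i)$ and $x(i')$ commute whenever $i\not\equiv i'\pmod\ell$. So the subgroups
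\[
X_i=\langle\, x(i'):i'\equiv i \pmod\ell\,\rangle,\qquad i\in\Z/\ell,
\]
commute with each other. All the $\hat g_i$ lie in $X_0$. With the convention $\hat r_0=\hat r_{n+1}=1$, the relation $\sigma^\tau=\sigma$ becomes
\[
\prod_{i=1}^{n+1}\big(\hat r_{i-1}^{\,-1}\hat r_i\big)^{\tau^i}=1 .
\]
The $i$-th factor lies in $X_i$, and the indices are distinct modulo $\ell$ because $n<\ell$. Each factor is the inverse of the product of the others, so it is central in its $X_i$. By induction on $i$, every $\hat r_i$ is central in $X_0$. If $w=1$ in $G$, then $\hat w$ is central in $X_0$, and so $v_w=1$.

We now construct a homomorphic image. Apply Lemma \ref{sc} to the free product of $G$, an infinite cyclic group $\langle g_0\rangle$, and a cyclic group $\langle\eta\rangle$ of order $p$. Take $d=1$, $j=p$, $\eta_i=\eta$, $\beta_i=g_i$ and $\epsilon_i=0$. We obtain a group $K\supset G*\langle g_0\rangle$ with elements $\eta,\xi$ such that $\eta^p=\xi^p=1$ and $V_i(\eta,\xi)=g_i$ for $0\le i\le h$.

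The group $\Lambda=\langle\tau,u\mid\tau^{\ell^2},\tau^u\tau^{-k}\rangle$ acts on $\Z/\ell^2$ on the right, by $i\tau=i+1$ and $iu=ki$. Let $\Omega$ be the orbit of the ordered pair $(0,\ell)$. The two entries of a pair in $\Omega$ are distinct, and congruent modulo $\ell$. Also $(\ell,0)\notin\Omega$, since $-1$ is not a square modulo $\ell$. Let $\phi_i\in K^\Omega$ have value $\eta$ on pairs with first entry $i$, value $\xi$ on pairs with second entry $i$, and value $1$ elsewhere. In the permutational wreath product $K^\Omega\rtimes\Lambda$ we have $\phi_i^\lambda=\phi_{i\lambda}$ for $\lambda\in\Lambda$.

Send $x$ to $\phi_0$, and send $\tau,u$ to themselves. The first four relators clearly map to $1$. So does the fifth, because $\phi_0$ and $\phi_1$ have disjoint supports. The supports of $\phi_0$ and $\phi_\ell$ meet only in $(0,\ell)$. Hence $\hat g_i$ maps to the function with value $g_i$ at $(0,\ell)$ and value $1$ elsewhere. Thus every $\hat r_i$ maps to $1$, and so does $\sigma$. We therefore have a homomorphism.

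The image of $v_w$ has value $[w,g_0]$ at $(0,\ell)$. This has infinite order in $G*\langle g_0\rangle$ when $w\ne1$, which proves (1). The quotient of $\langle\hat g_1,\dots,\hat g_h\rangle$ by the central subgroup generated by the $\hat r_i$ satisfies the relations of $G$, and it maps onto $G$ by $\hat g_i\mapsto g_i$. So it is isomorphic to $G$, which proves (2). Statement (3) can be read off from the same homomorphism and the projection to $\Lambda$.
\end{proof}

The following lemma is what produces an extra relation at no cost.

\begin{lem}\label{braid}
Let $s,m,d$ be elements of a group with $sms=msm$ and $[s,d]=1$. Put $y=(sm)^3s^{-6}$ and $\rho=m^{-2}s\,m^d$. Then $y$ commutes with $s$. The element $\rho$ commutes with $s$ if and only if $m^d=m^2sm^{-2}$, and in that case
\[
\rho=y\qquad\text{and}\qquad y^d=y^3 .
\]
\end{lem}

\begin{proof}
The braid relation implies that $z=(sm)^3$ is central in $\langle s,m\rangle$, so $y$ commutes with $s$. It also gives
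\[
(sm)\,s\,(sm)^{-1}=m,\qquad z=sm\,(sms)\,m=sm^2sm^2 .
\]
Since $m^2\rho=(sm)^d$, conjugating the first identity by $d$ gives $m^2\rho s\rho^{-1}m^{-2}=m^d$. This proves the equivalence.

Assume that these conditions hold. Then $sm^d=sm^2sm^{-2}=zm^{-4}$, so $\rho=zm^{-6}$. As $\rho$ commutes with $s$, so does $m^6$. Hence $m^6$ is central in $\langle s,m\rangle$. It is conjugate to $s^6$ in this subgroup, so $m^6=s^6$ and $\rho=zs^{-6}=y$. Finally,
\[
y^d=(sm^d)^3s^{-6}=z^3m^{-12}s^{-6}=z^3s^{-18}=y^3 .\qedhere
\]
\end{proof}

We must also know that these relations leave $y$ with large order.

\begin{lem}\label{heis}
There is a group $Q$ with elements $d,m$ such that, with $s=d^{2L}$,
\[
sms=msm,\qquad m^d=m^2sm^{-2},
\]
$d$ has infinite order, and $y=(sm)^3s^{-6}$ has order $n=(3^L-1)/2$. In $Q$ the element $x_i=y^{\Theta/q_i}$ has order $q_i$.
\end{lem}

\begin{proof}
The number $n$ is odd and prime to $3$. Let $R=(\Z/n)[\zeta]/(\zeta^2-\zeta+1)$, so that $\zeta^3=-1$ and $1-\zeta=\zeta^{-1}$. Let $\omega$ be the alternating bilinear form on $R$ with $\omega(1,\zeta)=1$. Let $E$ be the Heisenberg group $R\times\Z/n$, with product
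\[
(\alpha,a)(\beta,a')=(\alpha+\beta,\ a+a'+\omega(\alpha,\beta)).
\]
A unit $\gamma$ of $R$ acts on $E$ by $(\alpha,a)\mapsto(\gamma\alpha,\det(\gamma)a)$, where $\det(\gamma)$ is the determinant of multiplication by $\gamma$.

Put $\theta=1+\zeta$. Then $\theta^2=3\zeta$, so $\theta$ is a unit. Since $L\equiv1\pmod6$, we have $\theta^{2L}=3^L\zeta^L=\zeta$. Let $Q=E\rtimes\langle d\rangle$, where $d$ has infinite order and $e\mapsto e^d$ is the action of $\theta$. Then $s$ acts as $\zeta$. As $\det(\zeta)=1$, the conjugate $s_\alpha=s^{(\alpha,a)}$ does not depend on $a$. We have
\[
s_\alpha^{\,d}=s_{\theta\alpha},\qquad s_\beta^{\,s_\alpha}=s_{\alpha+\zeta(\beta-\alpha)} .
\]
Take $m=s_1$. Then $s^m=s_{1-\zeta}=s_{\zeta^{-1}}=m^{s^{-1}}$, which is the braid relation. Also
\[
m^2sm^{-2}=s_{1-\zeta^{-2}}=s_{1+\zeta}=m^d .
\]

To compute $y$, write $m=se$ with $e=(-\zeta,0)(1,0)=(1-\zeta,1)$. Then $(sm)^3=s^6e^{s^4}e^{s^2}e$, and
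\[
e^{s^4}e^{s^2}e=(-1,1)(\zeta,1)(1-\zeta,1)=(\zeta-1,1)(1-\zeta,1)=(0,2).
\]
So $y=(0,2)$, which has order $n$. Finally, $q_i\mid n$ and $\Theta/q_i=(n/q_i)\cdot2(3^L+1)$. The last factor is congruent to $4$ modulo $n$, so it is a unit, and $x_i$ has order $q_i$.
\end{proof}

The last lemma will let us separate the three commutators in $Z$.

\begin{lem}\label{sep}
Let $d,y$ be elements of a group such that $y^d=y^3$ and $y$ commutes with $d^{2L}$. Define $u,\delta,t_i,x_i$ from $d$ and $y$ as in \eqref{words1}.
\begin{enumerate}
\item We have $x_i^{q_i}=1$ and $x_i^\delta=x_i$. The elements $x_1,x_3$ commute with $u$, and $x_2^u=x_2^{3^{17}}$.
\item Let $f$ commute with $\delta$, and let $e$ be a positive integer. Then $[t_i,f]$ commutes with $\delta^e$ if and only if $f$ commutes with $x_i^e$.
\end{enumerate}
\end{lem}

\begin{proof}
Conjugation by $d^{2L}$ gives $y=y^{3^{2L}}$, so $y^\Theta=1$. Now (1) follows from Remark \ref{arith}. We have $t_i^\delta=t_i^{1+D}=t_ix_i$, and hence $t_i^{\delta^e}=t_ix_i^e$. Since $t_i$ and $x_i$ commute,
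\[
[t_i,f]^{\delta^e}=t_i^{-1}\,\big(x_i^{-e}f^{-1}x_i^{e}\big)\,t_i\,f .
\]
This equals $[t_i,f]$ exactly when $f$ commutes with $x_i^e$.
\end{proof}

We can now prove Theorem \ref{second}.

\begin{proof}[Proof of Theorem \ref{second}]
By two applications of Lemma \ref{wreath}(1), $v=1$ in $H$ if $w=1$ in $G$, and otherwise $v$ has infinite order in $H$.

\medskip
\emph{Relations that hold in $B$ for every $w$.} The word $Z$ is a word in $c$ and $y$, and both commute with $s$. By \eqref{B}, $\rho=m^{-2}sm^d$ commutes with $s$. Lemma \ref{braid} gives $\rho=y$, and therefore
\[
y^d=y^3,\qquad Z=1 .
\]
So Lemma \ref{sep} applies. The elements $f_1,f_2,f_3$ and $V_3(f_3,c)c^{-1}$ are words in $c,x_1,x_2,x_3$, so they commute with $\delta$.

Fix $i$ and let $e=q/q_i$. For $i'\ne i$ we have $x_{i'}^e=1$, so $\delta^e$ commutes with $[t_{i'},f_{i'}]$. Thus $\delta^e$ commutes with all the factors of $Z$ other than $[t_i,f_i]$. Since $Z=1$, it commutes with that factor as well. Hence $f_i$ commutes with $x_i^e$. As $e$ is prime to $q_i$, we obtain
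\begin{equation}\label{three}
[x_1,f_1]=[x_2,f_2]=[x_3,f_3]=1 .
\end{equation}

The element $b$ is a word in $x_3$ and $c$, so it commutes with $u$. Hence $\tau=x_2^b$ satisfies $\tau^{q_2}=1$ and $\tau^u=\tau^{3^{17}}$. Also $x_1^{q_1}=[x_1,u]=1$. The first two relations in \eqref{three} say that $[x_1,x_1^\tau]=1$ and $[\tau,\sigma(x_1,\tau)]=1$. These are the six relations of $H$, so there is a homomorphism
\begin{equation}\label{hom}
H\to B,\qquad x\mapsto x_1,\quad\tau\mapsto x_2^b,\quad u\mapsto d^{17}.
\end{equation}

\medskip
\emph{The case $w=1$.} By \eqref{hom}, $v(x_1,\tau)=1$ in $B$, so $f_3=d$. By \eqref{three}, $x_3=x_3^d=x_3^3$. Since $q_3$ is odd, $x_3=1$. Then $b=V_1(1,c)=1$, so $\tau=x_2$, and $f_1,f_2$ are powers of $y$. Also $V_3(f_3,c)=V_3(d,c)=1$. The relation $Z=1$ now reads
\[
c=[t_3,d]=t_3^2 .
\]
So $c$ is an even power of $y$. Then $d$ commutes with $y$, which gives $y=y^3$ and $y^2=1$. Hence $c=1$ and $s=1$, and the braid relation gives $m=1$.

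\medskip
\emph{The case $w\ne1$.} We will construct a group in which both relations of $B$ hold. Start with the group $Q$ of Lemma \ref{heis}. By Lemma \ref{braid}, in $Q$ we have $m^{-2}sm^d=y$ and $y^d=y^3$. Thus $\langle y,d\rangle=\langle y\rangle\rtimes\langle d\rangle$, and Lemma \ref{sep} applies in every group containing $Q$. We enlarge $Q$ four times.

By Lemmas \ref{wreath}(3) and \ref{heis}, the subgroups $\langle u,x_1\rangle\le Q$ and $\langle u,x\rangle\le H$ are both $\Z\times\Z/q_1$. Let $\Gamma_1$ be the amalgam of $Q$ and $H$ that identifies the two elements called $u$, and $x_1$ with $x$. The element $\delta=u^{253}$ is central in $H$, because $(3^{17})^{253}\equiv1\pmod{q_2}$.

The subgroups $\langle u,x_2\rangle$ and $\langle u,\tau\rangle$ of $\Gamma_1$ are both $\Z/q_2\rtimes\Z$, with $u$ acting as multiplication by $3^{17}$. So we can form the HNN extensions
\[
\Gamma_2=\langle\,\Gamma_1,\bb\mid u^{\bb}=u,\ x_2^{\bb}=\tau\,\rangle,\qquad
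\Gamma_3=\langle\,\Gamma_2,\nu\mid\delta^\nu=\delta,\ x_3^\nu=x_3\,\rangle .
\]
The subgroup $\langle\delta,v\rangle$ is free abelian of rank $2$, since $v$ has infinite order and lies in the kernel of the homomorphism in Lemma \ref{wreath}(3). The subgroup $\langle\delta,d^{-1}\nu\rangle$ is also free abelian of rank $2$, as the exponent sum in $\nu$ shows. So we can form
\[
\Gamma_4=\langle\,\Gamma_3,\bb'\mid\delta^{\bb'}=\delta,\ v^{\bb'}=d^{-1}\nu\,\rangle .
\]
Both $Q$ and $H$ embed in $\Gamma_4$. Put
\[
F_1=x^\tau,\qquad F_2=\bb\,\sigma\,\bb^{-1},\qquad F_3=d\,v^{\bb'}=\nu,\qquad
J=[t_1,F_1][t_2,F_2][t_3,F_3].
\]
Each $F_i$ commutes with $\delta$. Each $F_i$ also commutes with $x_i$: for $i=1,2$ this follows from the last two relators of $H$, and for $i=3$ from the definition of $\nu$. By Lemma \ref{sep}(2) with $e=1$, $J$ commutes with $\delta$.

It remains to adjoin $c$. We apply Lemma \ref{sc} to $M=\Gamma_4$, with $j=1000$ and
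\[
(\eta_i,\beta_i,\epsilon_i)=(x_3,\bb,0),\quad(x_1x_2,\bb',0),\quad(\nu,J^{-1},1)\qquad\text{for }i=1,2,3 .
\]
Clearly no $\eta_i$ lies in $\langle d\rangle$. The elements $\bb^{-1}x_3\in\Gamma_2$, $\bb'^{-1}x_1x_2\in\Gamma_4$ and $J\nu\in\Gamma_3$ have nonzero exponent sum in $\bb$, $\bb'$ and $\nu$ respectively. This verifies (i). For (ii), suppose that $(d^e)^{\eta_i}\in\langle d\rangle$, where we may assume $e\ge0$.
\begin{itemize}
\item If $i=1$, then $3^e\equiv1\pmod{q_3}$. So $17\mid e$, and $d^e$ is a power of $u$. It commutes with $x_3$ and $\bb$.
\item If $i=2$, then $3^e\equiv1\pmod{q_1q_2}$. So $4301\mid e$, and $d^e$ is a power of $\delta$. It commutes with $x_1x_2$ and $\bb'$.
\item If $i=3$, then Britton's lemma in $\Gamma_3$ gives $d^e\in\langle\delta,x_3\rangle$. So $d^e$ is a power of $\delta$. It commutes with $\nu$ and $J$.
\end{itemize}
We obtain a group $\Gamma\supset\Gamma_4$ and an element $c\in\Gamma$ with
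\[
c^{1000}=d,\qquad V_1(x_3,c)=\bb,\qquad V_2(x_1x_2,c)=\bb',\qquad V_3(\nu,c)=J^{-1}c .
\]

Evaluate the words \eqref{words1} and \eqref{words2} at this $c$ and at $m\in Q$. The words in \eqref{words1} give the elements of $Q$ with the same names. The words $b,b',\tau,f_i$ give $\bb,\bb',\tau,F_i$. Hence $Z$ gives $J\cdot J^{-1}c\cdot c^{-1}=1$. Since $sms=msm$ and $m^{-2}sm^d=y$ in $Q$, both relations in \eqref{B} hold in $\Gamma$. So there is a homomorphism $B\to\Gamma$ under which $c$ and $m$ have nontrivial images. Its composition with \eqref{hom} is the inclusion of $H$, so in this case $H$ embeds in $B$.
\end{proof}

Next we deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\kappa(a)$ be the minimum of the three quantities in the statement. Given $a$ and an integer $A$, one can decide whether $\kappa(a)\le A$. Indeed, up to the names of new generators only finitely many transformations apply to any presentation, and there are only finitely many van Kampen diagrams with a given boundary length and at most $A$ cells. Let $K(n)$ be the maximum of $\kappa(a)$ over all words $a$ with $l(a)\le n$ for which $\mu(a)$ presents the trivial group, or $0$ if there are none. We must show that $K(n)>F(n)$ for all large $n$. We may assume that $F$ is nondecreasing.

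The Novikov--Boone construction \cite[Chapter 12]{Rot} effectively assigns to each Turing machine $\mathcal M$ a finite presentation and a word which is trivial exactly when $\mathcal M$ halts on the blank tape. Let $a_{\mathcal M}$ be the word produced from these by Theorem \ref{second}. If $\mathcal M$ halts, then $\mu(a_{\mathcal M})$ presents the trivial group. If it does not, then $\kappa(a_{\mathcal M})=\infty$.

Consider machines with two tape symbols. Choose a strictly increasing computable function $\lambda$ such that $l(a_{\mathcal M})\le\lambda(i)$ for all machines with $i$ states. Let $\Phi(i,A)$ be the largest running time of an $i$-state machine with $\kappa(a_{\mathcal M})\le A$, or $0$ if there is none. These machines can be listed and they all halt, so $\Phi$ is computable.

Suppose that $K(n)\le F(n)$ for infinitely many $n$. For each large such $n$ choose $i$ with $\lambda(i)\le n<\lambda(i+1)$. Every halting machine with $i$ states satisfies
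\[
\kappa(a_{\mathcal M})\le K(n)\le F(\lambda(i+1)).
\]
So for infinitely many $i$, the largest running time of a halting $i$-state machine is at most $\Phi(i,F(\lambda(i+1)))$. This contradicts Rad\'o's theorem \cite{Rad} that this running time eventually exceeds every computable function of $i$.
\end{proof}

It remains to prove the consequences stated in Corollary \ref{cor}.

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Apply Theorem \ref{second} to a group with unsolvable word problem. The complex of a balanced presentation has Euler characteristic $1$, so it is contractible exactly when the group is trivial.

(2) By \cite{BDM} there is a finitely presented acyclic group $U$ containing every finitely presented group. Every central extension of $U$ splits, since $H_1(U)=H_2(U)=0$. Carry out our construction with $G=U$ and any $w\ne1$. By Lemma \ref{wreath}(2), $U$ embeds in $G_1$. By the same statement, $H$ contains a central extension of $G_1$. It therefore contains a central extension of $U$, and hence $U$ itself. We saw in the proof of Theorem \ref{second} that $H$ embeds in $B$.

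(3) We use Markov's construction (see \cite{FHK} for its algorithmic details). It assigns to a presentation a spin $5$-dimensional handlebody $W$, with one $0$-handle, a $1$-handle for each generator and a $2$-handle for each relator, together with a triangulation of $\partial W$. The fundamental group of $\partial W$ is the presented group. For $\mu(a_w)$ we have $\chi(\partial W)=2$. If the group is trivial, then $\partial W$ is a homotopy sphere, and it is homeomorphic to $S^4$ by Freedman's theorem \cite{Fre}. Otherwise $\partial W$ is not simply connected.

For the second statement we follow an observation of Gordon (cf.\ \cite{KLR}) and add one empty relator to $\mu(a_w)$. If the group is trivial, multiplying this relator by conjugates of the other two and their inverses turns it into $c$. Using it, we turn the first relator into $m^{-1}$, and then the second into the empty word. These operations are handle slides in $W$. After two cancellations, $W$ is a $5$-ball with one $2$-handle. Since $W$ is spin, it is $S^2\times B^3$, and $\partial W$ is PL homeomorphic to $S^2\times S^2$. If the group is nontrivial, then $\partial W$ is not simply connected.
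\end{proof}

\begin{thebibliography}{GKKL}

\bibitem[AK]{AK} S. Akbulut, R. Kirby, \emph{A potential smooth counterexample in dimension 4 to the Poincar\'e conjecture, the Schoenflies conjecture, and the Andrews--Curtis conjecture}, Topology 24 (1985), 375--390.

\bibitem[BDM]{BDM} G. Baumslag, E. Dyer, C. F. Miller III, \emph{On the integral homology of finitely presented groups}, Topology 22 (1983), 27--46.

\bibitem[Bri]{Bri} M. R. Bridson, \emph{The complexity of balanced presentations and the Andrews--Curtis conjecture}, arXiv:1504.04187.

\bibitem[Bur]{Bur} R. A. Burke, \emph{PL recognition after two $S^2\times S^2$ stabilisations is PSPACE-hard}, arXiv:2609.15890.

\bibitem[Cor]{Cor} Y. de Cornulier, \emph{Finitely presented wreath products and double coset decompositions}, arXiv:math/0509090.

\bibitem[Fre]{Fre} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

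\bibitem[FHK]{FHK} S. Friedl, T. Hirsch, M. Kegel, \emph{The unsolvability of the homeomorphism problem}, arXiv:2603.23630.

\bibitem[GKKL]{GKKL} R. M. Guralnick, W. M. Kantor, M. Kassabov, A. Lubotzky, \emph{Presentations of finite simple groups: a computational approach}, arXiv:0804.1396.

\bibitem[KLR]{KLR} M. Kegel, S. Y. Li, Q. Ren, \emph{Small undecidable groups and unrecognizable 4-manifolds}, arXiv:2609.10461.

\bibitem[Kou]{Kou} E. I. Khukhro, V. D. Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka notebook}.

\bibitem[Lac]{Lac} M. Lackenby, \emph{The stable Andrews--Curtis conjecture and thickenable presentations of the trivial group}, arXiv:2606.06122.

\bibitem[Lis]{Lis} B. Lishak, \emph{Balanced finite presentations of the trivial group}, arXiv:1504.00418.

\bibitem[LN]{LN} B. Lishak, A. Nabutovsky, \emph{Balanced presentations of the trivial group and four-dimensional geometry}, arXiv:1504.05927.

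\bibitem[LS]{LS} R. C. Lyndon, P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[NN]{NN} B. H. Neumann, H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959), 465--479.

\bibitem[Rad]{Rad} T. Rad\'o, \emph{On non-computable functions}, Bell System Tech. J. 41 (1962), 877--884.

\bibitem[Rot]{Rot} J. J. Rotman, \emph{An introduction to the theory of groups}, 4th ed., Springer, 1995.

\end{thebibliography}

\end{document}
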